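\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Mat}{\mathbb M}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bc}{\operatorname{bar}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\arsinh}{\operatorname{arsinh}}

\begin{document}

\title[Lipschitz extension into the trace class]{Nonpositive curvature and Lipschitz extension into noncommutative Lebesgue spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

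\begin{abstract}
Every Lipschitz map from a subset of a Hilbert space into the trace class, or into the predual of any von Neumann algebra, is shown to extend to the whole space with a universal loss in the Lipschitz constant. More precisely, these targets have metric Markov cotype $2$. The proof starts from an embedding obtained by gluing one map per scale: for $1\le p<2$, the $p/2$-snowflake of a noncommutative $L_p$-space is isometric to a subset of a Hadamard space. The embedding also shows that the trace class is a KS metric space, which answers a question of Naor and Schechtman.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and plan of the article}\ \\
This article solves Ball's extension problem for noncommutative $L_1$-spaces. We first recall what is known. The terms used here are defined in Sections \ref{notation} and \ref{markov}.

\medskip

Ball \cite{Ball} proved that a Lipschitz map from a subset of a Hilbert space into a $2$-uniformly convex Banach space extends to the whole space. His theorem covers $L_p$ and, by \cite{BCL}, the Schatten class $S_p$ for $1<p\le2$. The loss in the Lipschitz constant that it gives is of order $(p-1)^{-1/2}$, so it says nothing at $p=1$. Mendel and Naor \cite{MN} showed that a target only needs metric Markov cotype $2$. They found a closed subspace of $\ell_1$ without this property and asked whether $\ell_1$ has it. A positive answer for $\ell_1$ appeared in October 2026 \cite{OAI}. To our knowledge the noncommutative endpoint has remained open, already for the trace class $S_1$. We prove that the predual of every von Neumann algebra has metric Markov cotype $2$ with a universal constant (Theorem \ref{cotype}), and we deduce the extension theorem (Theorem \ref{extension}).

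\smallskip

Many metric inequalities in $L_1$ come from one fact: the square root of its distance is Hilbertian. The trace class has no such property, since it embeds neither uniformly nor coarsely into a Hilbert space (see \cite[Remark 3.3]{NS} and \cite{Ran}). Naor and Schechtman \cite{NS} asked whether $S_1$ satisfies their metric Kwapie\'n--Sch\"utt (KS) inequality, and they pointed to this fact as the reason their method could not decide. Jiao, Luo and Wu \cite{JLW} have recently proved that $S_1$ has sharp metric cotype. That is a different inequality, and we do not use it.

\smallskip

Our starting point is the construction of Baudier \cite{Bau}, which is a quantitative form of a criterion of Dadarlat and Guentner \cite{DG}. One chooses a \emph{fundamental map} for each scale, Lipschitz below that scale and saturated above it, and glues these maps in an $\ell_q$-sum of pointed metric spaces. In \cite{Bau} the fundamental maps come from the Gaussian kernel and take values in spheres. The gluing needs neither feature, and it tolerates logarithmic growth in place of saturation. We use horospherical maps into the cone of positive invertible operators, which has nonpositive curvature.

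\smallskip

The article has two parts. In the first, we glue the horospherical maps and embed the $p/2$-snowflake of $L_p(\MM)$ isometrically into a Hadamard space for $1\le p<2$ (Theorem \ref{snowflake}). This is a noncommutative substitute for Schoenberg's embedding \cite{Sch}. As an application we answer the question of Naor and Schechtman (Corollary \ref{KSL1}).

\smallskip

In the second part, we construct an approximate left inverse of the glued map for $p=1$. Its derivative is controlled by the distance to the image, thanks to a cancellation between consecutive scales. We can then average in the Hadamard space and return to $L_1(\MM)$.

\smallskip

The use of barycentric martingales is taken from \cite{MN} and \cite{EMN}. The outline of the second part is to average in the square root of the metric, return through a map that is flat on the image, and conclude with a fourth moment estimate. As we understand it, this is also the outline of the commutative proof in \cite{OAI}, with cuts and a scalar polynomial, and we claim no credit for it. The new ingredients are the embedding and its left inverse. No result of \cite{OAI} is used.

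\subsection{Notation and terminology}\label{notation}\ \\
We write $A\lesssim B$ when $A\le CB$ for a universal constant $C$. For a map $f$ between metric spaces, $\omega_f(t)$ is the supremum of $d(f(x),f(y))$ over $d(x,y)\le t$, and $\rho_f(t)$ is the infimum over $d(x,y)\ge t$. The map is a \emph{coarse embedding} if $\omega_f$ is finite and $\rho_f(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if $\rho_f(t)>0$ for $t>0$ and $\omega_f(t)\to0$ as $t\to0$. The \emph{$\theta$-snowflake} of $(X,d)$ is $(X,d^\theta)$.

\medskip

\paragraph{\textbf{Noncommutative Lebesgue spaces}}\ \\
For a von Neumann algebra $\MM$, let $L_p(\MM)$ be its Haagerup $L_p$-space. Thus $L_1(\MM)$ is the predual of $\MM$, and $L_p(B(\ell_2))=S_p$. We call $\MM$ \emph{tracial} if it is equipped with a faithful normal finite trace $\tr$. In that case $L_p(\MM)$ is the completion of $\MM$ for the norm $\|x\|_p=(\tr|x|^p)^{1/p}$. The algebra $\Mat_2(\MM)$ then carries the trace $X\mapsto\tr X_{11}+\tr X_{22}$, and $\|X_{12}\|_p\le\|X\|_p$. The operator norm is denoted by $\|\cdot\|$.

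Every finite subset of $L_p(\MM)$ lies in $L_p(e\MM e)$ for some $\sigma$-finite projection $e$. Questions about finite subsets therefore reduce to the tracial case by the following theorem.

\begin{theorem}[Haagerup--Junge--Xu {\cite[Theorem 3.1]{HJX}}]\label{reduction}
Let $\MM$ be $\sigma$-finite and $1\le p<\infty$. Then $L_p(\MM)$ is isometric to a $1$-complemented subspace of a Banach space which is the closure of an increasing union of isometric copies of $L_p$-spaces of tracial algebras.
\end{theorem}

\paragraph{\textbf{Hadamard spaces}}\ \\
A \emph{Hadamard space} is a complete CAT(0) space. Completions of CAT(0) spaces are Hadamard spaces. So are rescalings, $\ell_2$-sums and ultraproducts of pointed Hadamard spaces (see \cite{BH,Sturm}). We need three more facts from \cite{Sturm}.

First, every finitely supported probability measure $\nu$ has a barycenter $b=\bc(\nu)$, and for every point $o$,
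\begin{equation}\label{variance}
\int d(y,o)^2\,d\nu(y)\ge d(b,o)^2+\int d(y,b)^2\,d\nu(y).
\end{equation}
Second, for weights $\alpha_i\ge0$ of sum $1$,
\begin{equation}\label{contraction}
d\Big(\bc\big(\textstyle\sum_i\alpha_i\delta_{y_i}\big),\bc\big(\sum_i\alpha_i\delta_{y_i'}\big)\Big)\le\sum_i\alpha_i\,d(y_i,y_i').
\end{equation}
Third, any four points satisfy
\begin{equation}\label{quad}
d(y_1,y_3)^2+d(y_2,y_4)^2\le d(y_1,y_2)^2+d(y_2,y_3)^2+d(y_3,y_4)^2+d(y_4,y_1)^2.
\end{equation}

\subsection{Markov type and cotype}\label{markov}\ \\
Let $A=(a_{ij})$ be an $n\times n$ stochastic matrix that is reversible for a probability vector $\pi$. For points $x_1,\dots,x_n$ of a metric space and an integer $s\ge0$, set
$$D(s)^2=\sum_{i,j}\pi_i(A^s)_{ij}\,d(x_i,x_j)^2.$$
The space has \emph{Markov type $2$} with constant $M$ if $D(t)^2\le M^2tD(1)^2$ for all such data and all integers $t\ge1$. It has \emph{metric Markov cotype $2$} with constant $N$ if, for all such data and all integers $t\ge1$, it contains points $y_1,\dots,y_n$ with
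\begin{equation}\label{defcotype}
\sum_i\pi_i\,d(x_i,y_i)^2+t\sum_{i,j}\pi_ia_{ij}\,d(y_i,y_j)^2\le\frac{N^2}{t}\sum_{s=1}^tD(s)^2.
\end{equation}
We use the following version of Ball's theorem. It is the case of Banach targets in \cite[Theorem 1.11]{MN}.

\begin{theorem}[Ball, Mendel--Naor]\label{BMN}
Let $X$ be a metric space of Markov type $2$ with constant $M$, and let $Y$ be a Banach space of metric Markov cotype $2$ with constant $N$. Let $E\subset X$, let $f\colon E\to Y$ be Lipschitz, and let $S\subset X$ be finite. Then there is $F\colon S\to Y$ with $F=f$ on $S\cap E$ and $\Lip(F)\lesssim MN\Lip(f)$.
\end{theorem}

\section{Snowflake embeddings into Hadamard spaces}

\subsection{Gluing fundamental maps}\ \\
The next lemma adapts the gluing of \cite[Section 2]{Bau} to fundamental maps whose distances are computed by a trace.

\begin{lemma}\label{gluing}
Let $1\le p<2$. Let $h\colon[0,\infty)\to[0,\infty)$ be continuous and not identically zero, with $h(s)\lesssim\min\{s^2,\log^2(2+s)\}$. Let $\MM$ be tracial, and suppose that maps $\varphi_\tau$, $\tau>0$, from $\MM$ into a metric space with distance $\delta$ satisfy
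$$\delta(\varphi_\tau(x),\varphi_\tau(y))^2=\tr h(|x-y|/\tau).$$
For $\lambda>1$ set
$$\Sigma_\lambda(x,y)=\sum_{k\in\Z}\lambda^{kp}\,\delta(\varphi_{\lambda^k}(x),\varphi_{\lambda^k}(y))^2.$$
Then:
\begin{enumerate}
\item $\Sigma_\lambda(x,y)\le C\|x-y\|_p^p$, where $C$ depends only on $h$, $p$ and $\lambda$;
\item for every $\epsilon>0$ there are $\lambda>1$ and $c>0$ such that, for all $x,y\in\MM$,
$$(1-\epsilon)\|x-y\|_p^p\le c\,\Sigma_\lambda(x,y)\le(1+\epsilon)\|x-y\|_p^p.$$
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\kappa(u)=e^{pu}h(e^{-u})$ is continuous and nonnegative. It decays exponentially at $+\infty$ because $p<2$, and at $-\infty$ because $p>0$. We have $\Sigma_\lambda(x,y)=\tr H_\lambda(|x-y|)$, where $H_\lambda(0)=0$ and, for $s>0$,
$$H_\lambda(s)=\sum_{k\in\Z}\lambda^{kp}h(\lambda^{-k}s)=s^p\sum_{k\in\Z}\kappa(k\log\lambda-\log s).$$
The last sum is bounded in $s$, which gives (1). Multiplied by $\log\lambda$, it is a Riemann sum of $\kappa$ with mesh $\log\lambda$. As $\lambda\to1$ these Riemann sums converge to $\int_\R\kappa>0$, uniformly in $s$. This gives (2).
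\end{proof}

\subsection{Horospherical fundamental maps}\ \\
Let $\MM$ be tracial, and let $\PP$ be the set of positive invertible elements of $\Mat_2(\MM)$. Put
$$\delta(P,Q)=\|\log(P^{-1/2}QP^{-1/2})\|_2.$$
The following facts are classical for matrices. For tracial algebras see \cite{AL} and \cite{BHL}.

\begin{proposition}\label{cone}
$(\PP,\delta)$ is a CAT(0) space. For every invertible $g\in\Mat_2(\MM)$, the map $P\mapsto gPg^*$ is an isometry. The geodesic from $P$ to $Q$ is
$$\gamma(s)=P^{1/2}(P^{-1/2}QP^{-1/2})^sP^{1/2},\qquad0\le s\le1,$$
and $\|\gamma^{-1/2}\dot\gamma\gamma^{-1/2}\|_2=\delta(P,Q)$ for every $s$.
\end{proposition}

For $x\in\MM$ and $\tau>0$ define
$$\mathsf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad\varphi_\tau(x)=\mathsf n(x/\tau)\,\mathsf n(x/\tau)^*\in\PP.$$

\begin{lemma}\label{fundamental}
The maps $\varphi_\tau$ satisfy the assumptions of Lemma \ref{gluing} with $h(s)=8\arsinh^2(s/2)$.
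\end{lemma}

\begin{proof}
Let $u=(x-y)/\tau$. Since $\mathsf n(y/\tau)^{-1}\mathsf n(x/\tau)=\mathsf n(u)$, Proposition \ref{cone} gives
$$\delta(\varphi_\tau(x),\varphi_\tau(y))=\|\log(\mathsf n(u)\mathsf n(u)^*)\|_2.$$
The algebra is finite, so $u=v|u|$ with $v$ unitary. Conjugation by $\operatorname{diag}(v,1)$ takes $\mathsf n(|u|)$ to $\mathsf n(u)$, and we may therefore assume that $u\ge0$.

For a scalar $s\ge0$, the matrix $\mathsf n(s)\mathsf n(s)^*$ has determinant $1$ and trace $2+s^2$. Its eigenvalues are thus $e^{\pm2\arsinh(s/2)}$, and the squares of their logarithms add up to $h(s)$. Functional calculus gives the formula for the distance. Finally, $\arsinh(s/2)\le\min\{s/2,\log(1+s)\}$.
\end{proof}

\begin{theorem}\label{snowflake}
Let $\MM$ be a von Neumann algebra and $1\le p<2$. There are a Hadamard space $(Z,d)$ and a map $\Phi\colon L_p(\MM)\to Z$ such that
$$d(\Phi(x),\Phi(y))^2=\|x-y\|_p^p\qquad\text{for all }x,y\in L_p(\MM).$$
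\end{theorem}

\begin{proof}
Suppose first that $\MM$ is tracial. Fix $\epsilon>0$ and take $\lambda$ and $c$ from Lemma \ref{gluing}(2). Form the $\ell_2$-sum over $k\in\Z$ of copies of the completion of $\PP$, pointed at $1=\varphi_\tau(0)$, where the $k$-th copy has the distance $(c\lambda^{kp})^{1/2}\delta$. This is a Hadamard space. The map $x\mapsto(\varphi_{\lambda^k}(x))_{k\in\Z}$ sends $\MM$ into it, and the squared distance between the images of $x$ and $y$ is $c\,\Sigma_\lambda(x,y)$.

Now let $\MM$ be arbitrary, let $S\subset L_p(\MM)$ be a finite set containing $0$, and let $\epsilon>0$. By Theorem \ref{reduction}, we can approximate $S$ by bounded elements of a tracial algebra. The first paragraph then gives a map $f$ from $S$ into a Hadamard space with
$$\big|d(f(x),f(y))^2-\|x-y\|_p^p\big|\le\epsilon\qquad(x,y\in S).$$
Point this space at $f(0)$. The ultraproduct along an ultrafilter refining the order filter of the pairs $(S,\epsilon)$ is the required space $Z$, and the maps $f$ induce $\Phi$.
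\end{proof}

\subsection{Applications}
\subsubsection{Coarse embeddings of Schatten classes}\ \\
Eskenazis, Mendel and Naor \cite{EMN} proved that $\ell_p$ does not embed coarsely into any Hadamard space when $p>2$. Since $S_p$ contains $\ell_p$ and $S_2$ is a Hilbert space, Theorem \ref{snowflake} completes the picture.

\begin{corollary}
For $1\le p<\infty$, the Schatten class $S_p$ embeds coarsely into a Hadamard space if and only if $p\le2$. In particular, the Banach space $S_1$ embeds coarsely into a Hadamard space but not into a Hilbert space.
\end{corollary}

\subsubsection{The metric Kwapie\'n--Sch\"utt inequality}\ \\
Let $e_{jk}$ be the matrix units of $\Mat_n(\F_2)$, and let $\mathbf r_j=\sum_ke_{jk}$. Let $x\in\Mat_n(\F_2)$ and $k_1,\dots,k_n\in\{1,\dots,n\}$ be independent and uniformly distributed. Put $\xi_j=e_{jk_j}$ and $\xi=\xi_1+\dots+\xi_n$. Following \cite{NS}, a metric space $X$ is a \emph{KS space} with constant $C$ if, for every even $n$ and every $f\colon\Mat_n(\F_2)\to X$,
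$$\frac1n\sum_{j=1}^n\E\,d(f(x+\mathbf r_j),f(x))\le C\,\E\,d(f(x+\xi),f(x)).$$

\begin{proposition}\label{KS}
If $n$ is even and $f$ maps $\Mat_n(\F_2)$ into a Hadamard space, then
$$\frac1n\sum_{j=1}^n\E\,d(f(x+\mathbf r_j),f(x))^2\le16\,\E\,d(f(x+\xi),f(x))^2.$$
\end{proposition}

\begin{proof}
Set $f_0=f$, and let $f_j(y)$ be the barycenter of the law of $f_{j-1}(y+\xi_j)$. With $\zeta_j=\xi_{j+1}+\dots+\xi_n$, define
$$u_j=\E\,d(f_j(x+\zeta_j),f(x))^2,\qquad v_j=\E\,d(f_{j-1}(x+\xi_j),f_j(x))^2.$$
The expectation on the right-hand side of the proposition is $u_0$. Apply \eqref{variance} conditionally on $x$ and $\zeta_j$, with $o=f(x)$. Since $x+\zeta_j$ is uniform, this gives $u_{j-1}\ge u_j+v_j$. Hence $u_j\le u_0$ and $\sum_jv_j\le u_0$.

For $a\in\Mat_n(\F_2)$ let $\psi_j(a)=\E\,d(f_{j-1}(x+a),f_{j-1}(x))^2$. Applying \eqref{quad} to the images of $x$, $x+a$, $x+a+a'$ and $x+a'$ shows that
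$$\psi_j(a+a')\le\psi_j(a)+\psi_j(a').$$
By the triangle inequality through $f_j(x)$, the average of $\psi_j(e_{jk}+e_{jk'})$ over all pairs $(k,k')$ is at most $4v_j$. Its average over the pairs with $k\ne k'$ is then at most $8v_j$. Split $\mathbf r_j$ along a uniformly random perfect matching of $\{1,\dots,n\}$. Subadditivity gives $\psi_j(\mathbf r_j)\le\frac n2\cdot8v_j=4nv_j$.

Finally, go from $f(x)$ to $f(x+\mathbf r_j)$ through $f_{j-1}(x+\zeta_{j-1})$ and $f_{j-1}(x+\mathbf r_j+\zeta_{j-1})$. By Minkowski's inequality,
$$\big(\E\,d(f(x+\mathbf r_j),f(x))^2\big)^{1/2}\le2\sqrt{u_{j-1}}+\sqrt{\psi_j(\mathbf r_j)}\le2\sqrt{u_0}+2\sqrt{nv_j}.$$
The quadratic mean over $j$ of the right-hand side is at most $4\sqrt{u_0}$.
\end{proof}

Composing with the map $\Phi$ of Theorem \ref{snowflake} for $p=1$ answers the question in \cite{NS}.

\begin{corollary}\label{KSL1}
For every von Neumann algebra $\MM$, the space $L_1(\MM)$ is a KS space with constant $16$. In particular, $S_1$ is a KS space.
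\end{corollary}

\begin{corollary}
Let $1\le s<r<\infty$. Then $\ell_r(\ell_s)$ embeds neither coarsely nor uniformly into a Hadamard space, or into $L_p(\MM)$ with $1\le p\le2$.
\end{corollary}

\begin{proof}
By Theorem \ref{snowflake} it is enough to treat a map $F$ into a Hadamard space. Identify $\F_2$ with $\{0,a\}\subset\R$, and regard the rows of a matrix as elements of $\ell_s$. Proposition \ref{KS} gives $\rho_F(an^{1/s})\le4\,\omega_F(an^{1/r})$. Let $n\to\infty$, with $a=n^{-1/r}$ in the coarse case and $a=n^{-1/s}$ in the uniform case.
\end{proof}

\section{Lipschitz extension into noncommutative $L_1$-spaces}

\subsection{A flat left inverse of the glued map}\ \\
In this subsection $\MM$ is tracial and $p=1$. We keep finitely many dyadic scales. For $m\ge1$, equip the set of tuples $z=(P_k)_{-m\le k\le m}$ of elements of $\PP$ with the distance
$$d(z,z')^2=\sum_{k=-m}^m2^k\,\delta(P_k,P_k')^2.$$
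Its completion $Z_m$ is a Hadamard space. Put $\Phi_m(x)=(\varphi_{2^k}(x))_{-m\le k\le m}$. By Lemmas \ref{gluing}(1) and \ref{fundamental}, there is a universal constant $C_0$ such that
\begin{equation}\label{upper}
d(\Phi_m(x),\Phi_m(y))^2\le C_0\|x-y\|_1\qquad(x,y\in\MM).
\end{equation}

\begin{proposition}\label{inverse}
There are maps $\Psi_m\colon Z_m\to L_1(\MM)$ and, for each $x\in\MM$, numbers $\epsilon_m(x)$ tending to $0$ as $m\to\infty$, such that
\begin{equation}\label{almostinverse}
\|\Psi_m(\Phi_m(x))-x\|_1\le\epsilon_m(x)
\end{equation}
and, for all $z,z'\in Z_m$,
\begin{equation}\label{flat}
\|\Psi_m(z)-\Psi_m(z')\|_1\le d(z,z')\Big[\epsilon_m(x)+384\big(d(z,\Phi_m(x))+d(z,z')\big)\Big].
\end{equation}
\end{proposition}

The proof uses two derivative estimates, Lemmas \ref{frames} and \ref{resolvent}, which are proved in the Appendix.

\begin{proof}
\emph{Definition of $\Psi_m$.} By Lemma \ref{frames}, each $P\in\PP$ is uniquely of the form $gg^*$, where $g\in\Mat_2(\MM)$ is upper triangular with positive invertible diagonal entries. We call $g$ the \emph{frame} of $P$. The frame of $\varphi_\tau(x)$ is $\mathsf n(x/\tau)$.

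Let $\iota$ be the map on upper triangular matrices that halves the $(1,2)$ entry. It is conjugation by $\operatorname{diag}(1,2)$, so it is multiplicative. It also satisfies $\|\iota(T)\|_2\le\|T\|_2$.

Let $z=(P_k)$ be a tuple in $\PP$ with frames $g_k$, and set $g_{m+1}=1$. For $-m\le k\le m$ define
$$w_k=g_{k+1}^{-1}\,\iota(g_k),\qquad R_k=(1+w_kw_k^*)^{-1},\qquad V_k=R_kw_k,$$
and $\eta_k=\|R_k-\frac12\|_2+\|V_k-\frac12\|_2$. Put
$$\Psi_m(z)=-\sum_{k=-m}^m2^{k+3}(R_k)_{12},\qquad\eta(z)=\Big(\sum_{k=-m}^m2^k\eta_k^2\Big)^{1/2}.$$

\smallskip

\emph{Values on the image of $\Phi_m$.} Let $z=\Phi_m(x)$. Since $\iota(\mathsf n(2^{-k}x))=\mathsf n(2^{-k-1}x)$, we have $w_k=1$ for $k<m$. For these $k$, $R_k=V_k=\frac12$. At the top scale $w_m=\mathsf n(u)$ with $u=2^{-m-1}x$. As $m\to\infty$, in operator norm,
$$R_m=\frac12-\frac14\begin{pmatrix}0&u\\u^*&0\end{pmatrix}+O(\|u\|^2),\qquad V_m=\frac12+O(\|u\|).$$
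The trace is finite, so for fixed $x$ we obtain
\begin{equation}\label{onimage}
\|\Psi_m(\Phi_m(x))-x\|_1=O(2^{-m}),\qquad\eta(\Phi_m(x))=O(2^{-m/2}).
\end{equation}

\smallskip

\emph{Derivatives along a geodesic.} Let $z$ and $z'$ be two tuples in $\PP$, and let $\sigma=d(z,z')$. Join them by the path whose coordinates are the geodesics of Proposition \ref{cone}. Along this path put $T_k=g_k^{-1}\dot g_k$, so that $T_{m+1}=0$. By Lemma \ref{frames}, $T_k$ is upper triangular and $\sum_k2^k\|T_k\|_2^2\le\sigma^2$. Therefore the numbers $t_k=\|T_k\|_2+\|T_{k+1}\|_2$ satisfy
\begin{equation}\label{speed}
\Big(\sum_{k=-m}^m2^kt_k^2\Big)^{1/2}\le2\sigma.
\end{equation}
Differentiating the definition of $w_k$ gives
$$\dot w_k=-T_{k+1}w_k+w_k\,\iota(T_k).$$
We apply Lemma \ref{resolvent} with $S=T_{k+1}$ and $U=\iota(T_k)$. Its first estimate is $\|\dot R_k\|_2+\|\dot V_k\|_2\le4t_k$. Together with \eqref{speed}, this yields
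\begin{equation}\label{etalip}
|\eta(z)-\eta(z')|\le8\,d(z,z').
\end{equation}
Its second estimate is
$$\dot R_k=\tfrac14\big(T_{k+1}+T_{k+1}^*-\iota(T_k)-\iota(T_k)^*\big)+E_k,\qquad\|E_k\|_1\le3\eta_kt_k.$$
The adjoint of an upper triangular matrix has zero $(1,2)$ entry. Hence
$$-2^{k+3}(\dot R_k)_{12}=2^k(T_k)_{12}-2^{k+1}(T_{k+1})_{12}-2^{k+3}(E_k)_{12}.$$
When we sum over $k$, the first two terms telescope. Since $T_{m+1}=0$, the derivative of $\Psi_m$ along the path is
$$\dot\Psi_m=2^{-m}(T_{-m})_{12}-\sum_{k=-m}^m2^{k+3}(E_k)_{12}.$$
We have $\|(T_{-m})_{12}\|_1\le\tr(1)^{1/2}\|T_{-m}\|_2\le\tr(1)^{1/2}2^{m/2}\sigma$. By the Cauchy--Schwarz inequality and \eqref{speed},
\begin{equation}\label{derivative}
\|\dot\Psi_m\|_1\le2^{-m/2}\tr(1)^{1/2}\sigma+24\sum_{k=-m}^m2^k\eta_kt_k\le\big(2^{-m/2}\tr(1)^{1/2}+48\eta\big)\sigma,
\end{equation}
where $\eta$ is evaluated at the current point of the path.

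\smallskip

\emph{Conclusion.} By \eqref{etalip}, at every point of the path,
$$\eta\le\eta(\Phi_m(x))+8\big(d(z,\Phi_m(x))+d(z,z')\big).$$
Integrating \eqref{derivative} gives \eqref{flat} for tuples in $\PP$, with
$$\epsilon_m(x)=2^{-m/2}\tr(1)^{1/2}+48\,\eta(\Phi_m(x))+\|\Psi_m(\Phi_m(x))-x\|_1.$$
This choice also gives \eqref{almostinverse}, and $\epsilon_m(x)\to0$ by \eqref{onimage}. In particular $\Psi_m$ is Lipschitz on bounded sets. It therefore extends to the completion $Z_m$, with values in $L_1(\MM)$, and \eqref{flat} persists.
\end{proof}

\subsection{Metric Markov cotype}\ \\
The square of the main term in \eqref{flat} is exactly what a fourth moment controls.

\begin{lemma}\label{fourth}
Let $Y$ be a random point with finitely many values in a Hadamard space, and let $b$ be its barycenter. For every point $o$,
$$\E\Big[d(Y,b)^2\big(d(b,o)+d(Y,b)\big)^2\Big]\le17\big(\E\,d(Y,o)^4-d(b,o)^4\big).$$
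\end{lemma}

\begin{proof}
Write $e=d(Y,b)$, $a=d(b,o)$ and $u=d(Y,o)$. We have
$$u^4-a^4=2a^2(u^2-a^2)+(u^2-a^2)^2,$$
and $\E(u^2-a^2)\ge\E e^2$ by \eqref{variance}. Hence
$$\E u^4-a^4\ge\E\big[2a^2e^2+(u^2-a^2)^2\big].$$
If $e\le4a$, then $e^4\le16a^2e^2$. If $e>4a$, then $u\ge e-a\ge3e/4$, so $u^2-a^2\ge e^2/2$. In both cases $e^4\le16a^2e^2+4(u^2-a^2)^2$. It follows that
$$e^2(a+e)^2\le2a^2e^2+2e^4\le17\big[2a^2e^2+(u^2-a^2)^2\big].$$
Taking expectations completes the proof.
\end{proof}

We will average up to a geometric time. The next lemma compares this average with the one in \eqref{defcotype}.

\begin{lemma}\label{geometric}
In the notation of Section \ref{markov}, let
$$B^2=\frac1t\sum_{s=1}^tD(s)^2,\qquad\theta=\frac1{t+1},\qquad G=\theta\sum_{s\ge0}(1-\theta)^sA^s.$$
Then $\sum_{i,j}\pi_iG_{ij}\,d(x_i,x_j)^2\le54B^2$.
\end{lemma}

\begin{proof}
Run the stationary chain with transition matrix $A$. Minkowski's inequality gives $D(s)\le D(u)+D(|s-u|)$ for all $s,u\ge0$. Fix $1\le s\le t$ and take the quadratic mean over $u\in\{1,\dots,t\}$. Each value of $|s-u|$ occurs at most twice, and $D(0)=0$. So $D(s)\le B+\sqrt2B\le3B$. By subadditivity, $D(s)\le3B(1+s/t)$ for every $s\ge0$.

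The distribution $(\theta(1-\theta)^s)_{s\ge0}$ has mean $t$ and second moment $2t^2+t$. The average of $(1+s/t)^2$ is therefore at most $6$, and the average of $D(s)^2$ is at most $54B^2$.
\end{proof}

\begin{theorem}\label{cotype}
There is a universal constant $N$ such that, for every von Neumann algebra $\MM$, the space $L_1(\MM)$ has metric Markov cotype $2$ with constant $N$.
\end{theorem}

\begin{proof}
Fix $A$, $\pi$, $t$ and $x_1,\dots,x_n$, and keep the notation of Lemma \ref{geometric}. Suppose first that $\MM$ is tracial and that $x_1,\dots,x_n\in\MM$.

\smallskip

\emph{Averaging in $Z_m$.} Put $z_i=\Phi_m(x_i)$ and $\Delta^2=C_0\max_i\|x_i-x_1\|_1$. By \eqref{upper}, the points $z_i$ lie in the closed ball of radius $\Delta$ about $z_1$. By \eqref{variance}, this ball is stable under taking barycenters. By \eqref{contraction} and Banach's fixed point theorem for the supremum distance, it contains points $b_1,\dots,b_n$ with
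$$b_i=\bc\Big(\theta\,\delta_{z_i}+(1-\theta)\sum_ja_{ij}\,\delta_{b_j}\Big)\qquad(1\le i\le n).$$
Write $e_i=d(b_i,z_i)$, $e_{ij}=d(b_i,b_j)$ and $d_{il}=d(b_i,z_l)$. Set
$$\Lambda_{il}=e_i^2(d_{il}+e_i)^2+t\sum_ja_{ij}\,e_{ij}^2(d_{il}+e_{ij})^2.$$
Since $1-\theta=t\theta$, Lemma \ref{fourth} with $o=z_l$ gives
$$\frac{\theta}{17}\Lambda_{il}\le\theta\,d(z_i,z_l)^4+(1-\theta)\sum_ja_{ij}\,d_{jl}^4-d_{il}^4.$$
Multiply by $G_{li}$ and sum over $i$. Because $G(I-(1-\theta)A)=\theta I$, the last two terms contribute $-\theta d_{ll}^4\le0$. Now average over $l$ with the weights $\pi_l$. By \eqref{upper} and Lemma \ref{geometric},
\begin{equation}\label{energy}
\sum_{l,i}\pi_lG_{li}\Lambda_{il}\le17\sum_{l,i}\pi_lG_{li}\,d(z_i,z_l)^4\le17\cdot54\,C_0^2B^2.
\end{equation}

\smallskip

\emph{Returning to $L_1(\MM)$.} Let $y_i=\Psi_m(b_i)$ and $\epsilon=\max_l\epsilon_m(x_l)$. For every $l$, inequality \eqref{flat} with $z=b_i$ and $x=x_l$ gives
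\begin{align*}
\|y_i-\Psi_m(z_i)\|_1&\le e_i\big[\epsilon+384(d_{il}+e_i)\big],\\
\|y_i-y_j\|_1&\le e_{ij}\big[\epsilon+384(d_{il}+e_{ij})\big].
\end{align*}
The numbers $e_i$ and $e_{ij}$ are at most $2\Delta$. So for all $i$ and $l$,
$$\|y_i-\Psi_m(z_i)\|_1^2+t\sum_ja_{ij}\|y_i-y_j\|_1^2\le8(1+t)\Delta^2\epsilon^2+2\cdot384^2\Lambda_{il}.$$
Multiply by $\pi_lG_{li}$, sum over $l$ and $i$, and recall that $\sum_l\pi_lG_{li}=\pi_i$. Using \eqref{almostinverse} and \eqref{energy} we get
\begin{equation}\label{approx}
\sum_i\pi_i\|x_i-y_i\|_1^2+t\sum_{i,j}\pi_ia_{ij}\|y_i-y_j\|_1^2\le N_0^2B^2+\big(2+16(1+t)\Delta^2\big)\epsilon^2,
\end{equation}
where $N_0^2=4\cdot384^2\cdot17\cdot54\,C_0^2$. The last term tends to $0$ as $m\to\infty$.

\smallskip

\emph{The general case.} Let $\MM$ be arbitrary and $x_1,\dots,x_n\in L_1(\MM)$. Passing to a corner, we may assume that $\MM$ is $\sigma$-finite. In the space given by Theorem \ref{reduction}, approximate the $x_i$ by bounded elements of one of the tracial algebras. Apply \eqref{approx} to these elements, and map the resulting points into $L_1(\MM)$ by the contractive projection. The left-hand side of \eqref{defcotype} is then at most $N_0^2B^2$ plus an arbitrarily small error. If $B>0$, this proves \eqref{defcotype} with $N=N_0+1$. If $B=0$, then $D(1)=0$ and we can take $y_i=x_i$.
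\end{proof}

\subsection{Application to Ball's extension problem}

\begin{theorem}\label{extension}
Let $X$ be a metric space of Markov type $2$ with constant $M$, let $E\subset X$, and let $\MM$ be a von Neumann algebra. Every Lipschitz map $f\colon E\to L_1(\MM)$ has an extension $F\colon X\to L_1(\MM)$ with
$$\Lip(F)\lesssim M\Lip(f).$$
\end{theorem}

\begin{proof}
We may assume that $E$ contains a point $x_0$. For each finite set $S\subset X$ containing $x_0$, Theorems \ref{BMN} and \ref{cotype} give a map $F_S\colon S\to L_1(\MM)$ that agrees with $f$ on $S\cap E$, with $\Lip(F_S)\lesssim M\Lip(f)$. For fixed $x$, the vectors $F_S(x)$ with $S\ni x$ are bounded, because $F_S(x_0)=f(x_0)$. Take their weak$^*$ limit in $L_1(\MM)^{**}$ along an ultrafilter refining the order filter of the sets $S$. This defines an extension of $f$ with values in the bidual and the same Lipschitz bound. It remains to compose with the contractive projection of $L_1(\MM)^{**}=\MM^*$ onto the normal functionals \cite[Theorem III.2.14]{Tak}.
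\end{proof}

Hilbert spaces have Markov type $2$ with constant $1$ \cite{Ball}. For $2\le q<\infty$, the spaces $L_q$ and $S_q$ have Markov type $2$ with a constant $\lesssim\sqrt q$, by \cite{NPSS} and \cite{BCL}.

\begin{corollary}
A Lipschitz map from a subset of a Hilbert space into $S_1$ extends to the whole space, with a universal multiplicative loss in the Lipschitz constant. For subsets of $L_q$ or $S_q$ with $2\le q<\infty$, the loss is $\lesssim\sqrt q$.
\end{corollary}

\section{Conclusion}
The table compares the commutative and noncommutative situations. The second column gives the kind of space that contains the $p/2$-snowflake isometrically. The third gives the source of the extension theorem for maps defined on subsets of a Hilbert space. We have not tried to optimize the constant in Theorem \ref{cotype}.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
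\hline
Space & $p/2$-snowflake & Lipschitz extension\\
\hline
$\ell_p$, $1<p<2$ & Hilbert space \cite{Sch} & \cite{Ball}\\
\hline
$\ell_1$ & Hilbert space \cite{Sch} & \cite{OAI}\\
\hline
$S_p$, $1<p<2$ & Hadamard space, Theorem \ref{snowflake} & \cite{Ball,BCL}\\
\hline
$S_1$ and every $L_1(\MM)$ & Hadamard space, Theorem \ref{snowflake} & Theorem \ref{extension}\\
\hline
\end{tabular}
\end{center}

\section{Appendix}
\paragraph{\textbf{Frames and resolvents}} We prove the two estimates used in Proposition \ref{inverse}. Paths are of class $C^1$ for the operator norm.

\begin{lemma}\label{frames}
Each $P\in\PP$ has a unique factorization $P=gg^*$ with
$$g=\begin{pmatrix}a&v\\0&c\end{pmatrix},\qquad a,c\in\MM\text{ positive and invertible}.$$
Along a path $P(s)$ in $\PP$, the frames $g(s)$ form a path. The matrix $T=g^{-1}\dot g$ is upper triangular, and
$$\|T\|_2\le\|P^{-1/2}\dot PP^{-1/2}\|_2.$$
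\end{lemma}

\begin{proof}
The equation $P=gg^*$ is equivalent to
$$c=P_{22}^{1/2},\qquad v=P_{12}c^{-1},\qquad a=(P_{11}-P_{12}P_{22}^{-1}P_{21})^{1/2}.$$
The elements under the square roots are positive and invertible, so these formulas depend smoothly on $P$.

We have $g=P^{1/2}W$ with $W$ unitary, and $g^{-1}\dot P(g^*)^{-1}=T+T^*$. Therefore
$$\|P^{-1/2}\dot PP^{-1/2}\|_2^2=\|T+T^*\|_2^2=2\|T\|_2^2+2\operatorname{Re}\tr(T^2).$$
The matrix $T$ is upper triangular with diagonal entries $a^{-1}\dot a$ and $c^{-1}\dot c$. Since $\dot a$ and $\dot c$ are self-adjoint,
$$\tr(T^2)=\|a^{-1/2}\dot aa^{-1/2}\|_2^2+\|c^{-1/2}\dot cc^{-1/2}\|_2^2\ge0.\qedhere$$
\end{proof}

\begin{lemma}\label{resolvent}
Let $w(s)$ be a path in a tracial algebra with $\dot w=-Sw+wU$. Put $R=(1+ww^*)^{-1}$ and $V=Rw$, and let
$$\eta=\|R-\tfrac12\|_2+\|V-\tfrac12\|_2,\qquad t=\|S\|_2+\|U\|_2.$$
Then
$$\|\dot R\|_2+\|\dot V\|_2\le4t\qquad\text{and}\qquad\big\|\dot R-\tfrac14(S+S^*-U-U^*)\big\|_1\le3\eta t.$$
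\end{lemma}

\begin{proof}
Let $Q=ww^*$ and $K=U+U^*$. Then $\dot Q=-SQ-QS^*+wKw^*$ and $QR=RQ=1-R$. From $\dot R=-R\dot QR$ and $\dot V=\dot Rw+R\dot w$ we get
\begin{align*}
\dot R&=RS(1-R)+(1-R)S^*R-VKV^*,\\
\dot V&=-RSV+(1-R)S^*V-VKV^*w+VU.
\end{align*}
We have $0\le R\le1$. Moreover $VV^*=Q(1+Q)^{-2}\le\frac14$, and $V^*w=w^*w(1+w^*w)^{-1}$ is a contraction. Hence
$$\|\dot R\|_2\le2\|S\|_2+\tfrac12\|U\|_2,\qquad\|\dot V\|_2\le\|S\|_2+\tfrac32\|U\|_2,$$
which gives the first estimate.

For the second, write
\begin{align*}
RS(1-R)-\tfrac14S&=(R-\tfrac12)S(1-R)-\tfrac12S(R-\tfrac12),\\
VKV^*-\tfrac14K&=(V-\tfrac12)KV^*+\tfrac12K(V^*-\tfrac12).
\end{align*}
We use H\"older's inequality $\|XY\|_1\le\|X\|_2\|Y\|_2$. The first expression and its adjoint each have $L_1$-norm at most $\frac32\|R-\frac12\|_2\|S\|_2$. The second has $L_1$-norm at most $\|V-\frac12\|_2\|K\|_2\le2\|V-\frac12\|_2\|U\|_2$. The sum of these three bounds is at most $3\eta t$.
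\end{proof}

\end{document}
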